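\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Oc}{\mathbb{O}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rank}{rank}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theo}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{question}[proposition]{Question}

\title{The failure of Ramos's conjecture for three or more hyperplanes:
an approach through dyadic powers of Euler classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

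\begin{document}
\maketitle

\begin{abstract}
Let $\Delta(j,k)$ be the least dimension in which any $j$ masses can be cut
simultaneously into $2^k$ equal parts by $k$ hyperplanes. Ramos conjectured that
$\Delta(j,k)=\lceil(2^k-1)j/k\rceil$. Counterexamples were found recently for $k=2$ and
for $(j,k)=(1,4)$. We prove that, for every $k\geq3$, the formula is correct for only
finitely many $j$, and that for almost all $j$ it is too small by at least a constant
multiple of $\log j$. We first show that, in a range of dimensions starting at the
conjectured one, equipartitions always exist if and only if a certain stable cohomotopy
Euler class is non-zero. We then deduce the vanishing of this class from the binary
expansion of $j$. A small instance of our bounds is $\Delta(12,3)\geq29$.
\end{abstract}

\medskip
\noindent{\it 2020 Mathematics Subject Classification}: 52A37, 55M20, 55Q55, 55S91.

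\noindent{\it Keywords and phrases}: Hyperplane equipartition, Ramos conjecture,
cohomotopy Euler class, removal of singularities, binary expansion.

\tableofcontents

\section{Introduction and motivation}
Hyperplane equipartitions go back to a question of Gr\"unbaum~\cite{Gr}. A \emph{mass} on
$\R^d$ is a Borel probability measure that vanishes on affine hyperplanes, and $k$
hyperplanes \emph{equipartition} it if each of their $2^k$ orthants has measure $2^{-k}$.
Gr\"unbaum asked whether this can always be achieved with $k=d$. The answer is yes for
$d\leq3$ (Hadwiger~\cite{Had}) and no for $d\geq5$ (Avis~\cite{Av}). Ramos~\cite{Ra} gave
the problem its present form: find the least dimension $d=\Delta(j,k)$ in which any $j$
masses have a common equipartition by $k$ hyperplanes. The ham sandwich theorem says that
$\Delta(j,1)=j$. In general,
\begin{equation}\label{bounds}
\Big\lceil\frac{2^k-1}{k}\,j\Big\rceil\;\leq\;\Delta(j,k)\;\leq\;
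j+(2^{k-1}-1)\,2^{\lfloor\log_2j\rfloor},
\end{equation}
by~\cite{Ra} and by Mani-Levitska, Vre\'cica and \v{Z}ivaljevi\'c~\cite{MVZ},
respectively. Ramos conjectured that the lower bound, which compares the numbers of
equations and unknowns, is the exact value.

\medskip
The conjecture holds for $k=2$ when $j$ is within one of a power of two, and for $k=3$
when $j=1,2,4$; see~\cite{BFHZ1,BFHZ2}. The first counterexamples appeared in 2026.
Sober\'on~\cite{So} gave a computer-assisted proof that $\Delta(1,4)=5$, and
Frick~\cite{Fr} showed that the conjecture fails for $k=2$ when $j\equiv2\bmod4$ and
$j\geq6$. Each of these constructions raises the lower bound in~(\ref{bounds}) by one. As
far as we know, the conjecture has remained open for $k=3$ and for every $k\geq5$, and
$(1,4)$ has been the only known exception with $k>2$.

\medskip
We show that, with three or more hyperplanes, the conjectured value is eventually always
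wrong. Fix $k\geq3$. By Theorem~\ref{alllarge},
\begin{equation}\label{main1}
\Delta(j,k)>\Big\lceil\frac{2^k-1}{k}\,j\Big\rceil
\quad\text{for every }j\geq2^{6k^2+6},
\end{equation}
and in fact
\begin{equation}\label{main2}
k\,\Delta(j,k)\geq(2^k-1)j+7\cdot2^{k-3}\quad\text{for every sufficiently large }j.
\end{equation}
This is in contrast with one and two hyperplanes, where the conjecture holds for
infinitely many $j$. No additive constant repairs the formula: by
Theorem~\ref{logarithmic} there is $c_k>0$ such that
\begin{equation}\label{main3}
\Delta(j,k)\geq\frac{2^k-1}{k}\,j+c_k\log j
\quad\text{for all $j$ outside a set of density zero.}
\end{equation}
There are also counterexamples of moderate size. By Proposition~\ref{small}, every
multiple $j\geq4k$ of $k$ is one.

\medskip
Topology has been used in this problem to prove upper bounds, since a non-zero Euler
class forces an equipartition. Our first step (Theorem~\ref{realization}) is a converse.
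In a range of dimensions, the vanishing of a stable cohomotopy Euler class produces masses
with no equipartition. Converses of this kind are known for embeddings
(Haefliger~\cite{Hae}) and for Tverberg points (Mabillard and Wagner~\cite{MW}). Our
masses are perturbations of a Gaussian, an idea we take from~\cite{So}. They are
constructed one at a time, following the removal of singularities of Gromov and
Eliashberg~\cite{GE}.

\medskip
The second step is to make the Euler class vanish. Here we use an idea from the work of
Cadavid-Aguilar, Gonz\'alez and Guzm\'an-S\'aenz~\cite{CGG} on the higher topological
complexity of real projective spaces. They study the gap between the dimension of a
product of projective spaces and the length of the longest non-zero product of mod~2
classes $x_1+x_i$. To bound the gap from below, they write $(x_1+x_i)^{2^eq}$ as
$(x_1^{2^e}+x_i^{2^e})^q$ and count exponents in the new variables
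$x_i^{2^e}$~\cite[Theorem~3.3]{CGG}. The answer is expressed through a block of binary
digits. Our Euler class also restricts, mod~2, to a product of linear forms. Its vanishing
mod~2 is not enough for our purposes. However, for large $e$ the same change of variables
is valid in a Postnikov truncation of stable cohomotopy, where the Euler class is the only
obstruction. This reduces the problem to the 2-divisibility of some coefficients of an
integer polynomial (Theorem~\ref{vanishing}). The leading binary digit then
gives~(\ref{main1}) and~(\ref{main2}), and the other digits give~(\ref{main3}). A
classical precedent for gaining dimensions digit by digit is Milgram's construction of
immersions of projective spaces~\cite{Mi}.

\medskip
Section~\ref{prelim} fixes notation. The two steps occupy Sections~\ref{geometric}
and~\ref{cohomotopy}. The bounds~(\ref{main1})--(\ref{main3}) are proved in
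Section~\ref{binary}, and Section~\ref{example} treats the counterexamples of moderate
size.

\section{Preliminaries}\label{prelim}
Throughout, $k\geq3$ and $N=2^k-1$. The integers $j\geq2$ and $d$ are such that the
\emph{gap}
$$\delta=kd-Nj$$
is non-negative. Since masses can be projected to lower dimensions, $\Delta(j,k)>d$ holds
exactly when some $j$ masses on $\R^d$ have no common equipartition.

\medskip
Let $W=G\rtimes\Sym_k$ be the group of signed permutations, where $G=\{\pm1\}^k$ is
generated by $k$ \emph{flips}. Let $U=\R^N$ have coordinates indexed by the non-empty
subsets $I$ of $[k]=\{1,\ldots,k\}$. The $i$-th flip changes the sign of the coordinates
with $i\in I$, and $\Sym_k$ permutes the coordinates. Equivalently, $U$ is the space of
functions of mean zero on the vertices of the $k$-cube. Hence, for a subgroup $H\leq W$,
\begin{equation}\label{fixed}
U^H\neq0\quad\text{unless $H$ is transitive on the vertices of the cube.}
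\end{equation}
We write $U=U_{\leq2}\oplus U_{\geq3}$ according to the size of $I$, and use the same
subscripts for the components of a map into $U$.

An oriented hyperplane has an equation $\langle u,x\rangle=b$ with $|u|=1$. Together with
two hyperplanes at infinity, these form a sphere $S^d$. For a $k$-tuple $h=(u_i,b_i)_i$
and a linear combination $\mu$ of masses, put
$$\chi_I(h,x)=\prod_{i\in I}\sgn\big(\langle u_i,x\rangle-b_i\big),\qquad
F^\mu_I(h)=\int\chi_I(h,x)\,d\mu(x).$$
This defines a continuous $W$-map $F^\mu\colon(S^d)^k\to U$. If $\mu$ is a mass, the zeros
of $F^\mu$ are its equipartitions. They have no empty orthant, so they lie in the open set
$\cH\subset(S^d)^k$ of tuples of finite hyperplanes with linearly independent normals.

The group $W$ acts freely on $\cH$. The Stiefel manifold $V$ of orthonormal $k$-frames in
$\R^d$ sits in $\cH$ with all $b_i=0$. Polar decomposition gives a $W$-diffeomorphism
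$\cH\cong V\times\Omega$, where $\Omega\subset U_{\leq2}$ is a convex open neighborhood of
the origin, with coordinates $b_i$ and $\rho_{il}=\langle u_i,u_l\rangle$ for $i<l$. Let
$\gamma$ be the standard Gaussian mass on $\R^d$.

\begin{lemma}\label{gauss}
On $\cH$, the map $F^\gamma$ is a smooth function of the coordinate $w\in\Omega$ alone.
The only zero of $F^\gamma_{\leq2}$ is $w=0$, and it is non-degenerate. Moreover
$F^\gamma_{\geq3}=O(|w|^2)$ near $w=0$.
\end{lemma}

\begin{proof}
The variables $\langle u_i,x\rangle$ are standard Gaussians with correlations
$\rho_{il}$, which gives the first claim. The function $F^\gamma_{\{i\}}$ is an odd
function of $b_i$ with negative derivative, and
$F^\gamma_{\{i,l\}}=\frac2\pi\arcsin\rho_{il}$ when $b_i=b_l=0$. This gives the second
claim. If $|I|\geq3$ and $w$ lies on a coordinate axis, then some factor of $\chi_I$ has
mean zero and is independent of the others. So $F^\gamma_I$ vanishes on all the axes, and
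its differential at the origin is zero.
\end{proof}

A representation and its associated vector bundles will be denoted by the same symbol. The
bundle of interest is
$$\zeta=U_{\geq3}\oplus U^{\oplus(j-1)}\quad\text{over the closed manifold }V/W.$$
Since $\dim V=kd-\binom{k+1}2$ and $\dim U_{\leq2}=\binom{k+1}2$, we have
$\dim V-\rank\zeta=\delta$.

For a commutative ring spectrum $R$ and a virtual bundle $\xi$ over $X$, write
$R^\xi(X)=[X^{-\xi},R]$. If $\xi$ is an actual bundle, its zero section defines the Euler
class $e(\xi)\in R^\xi(X)$. This class is natural, is multiplicative in $\xi$, and
vanishes if $\xi$ has a nowhere zero section. An $R$-orientation of $\xi$ lets us regard
it as an element of $R^{\rank\xi}(X)$. For the sphere spectrum $\Sph$ there is a converse,
see~\cite{Cr}.

\begin{proposition}\label{crabb}
Let $\xi$ be a vector bundle over a finite complex $X$ with $\dim X\leq2\rank\xi-3$. If
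$e(\xi)=0$ in $\Sph^\xi(X)$, then $\xi$ has a nowhere zero section.
\end{proposition}

\section{Geometric input}\label{geometric}
The goal of this section is the following equivalence.

\begin{theo}\label{realization}
Assume that
\begin{equation}\label{range}
2(\delta+N)\leq d-\max\{j,2k\}.
\end{equation}
Then the following are equivalent.
\begin{enumerate}
\item[(i)] $\Delta(j,k)>d$.
\item[(ii)] $e(\zeta)=0$ in $\Sph^\zeta(V/W)$.
\item[(iii)] There is a nowhere zero $W$-map $V\to U_{\geq3}\oplus U^{\oplus(j-1)}$.
\end{enumerate}
\end{theo}

\begin{remark}\label{rangerem}
For $j\geq2k$ the theorem covers the dimensions
$$\frac Nk\,j\;\leq\;d\;\leq\;\frac{(2N-1)j-2N}{2k-1},$$
an interval whose length grows linearly with $j$. To check~(\ref{range}) we shall use the
inequality $d-j\geq Nj/(2k)$, which follows from $\delta\geq0$ and $N\geq2k$.
\end{remark}

The proof follows two lemmas. Let $\cD$ be the Banach space of bounded continuous
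functions on $\R^d$, and write $F^\phi=F^{\phi\gamma}$ for $\phi\in\cD$. Turning a linear
hyperplane by an angle $\theta$ sweeps out Gaussian measure $\theta/\pi$, so $F^\phi$ is
Lipschitz on $V$. These maps are very special among the $W$-maps $V\to U$. For instance,
$F^\phi_I$ depends only on the $u_i$ with $i\in I$. The first lemma shows that they are
nevertheless dense on suitable subsets of $V$.

\begin{definition}
A compact $W$-invariant set $\Sigma\subset V$ is \emph{skew} if any two of its frames that
lie in different $W$-orbits span subspaces of $\R^d$ meeting only at the origin.
\end{definition}

\begin{lemma}\label{interpolation}
If $\Sigma$ is skew, every continuous $W$-map $\Sigma\to U$ is a uniform limit of maps
$F^\phi|_\Sigma$ with $\phi\in\cD$.
\end{lemma}

\begin{proof}
Suppose not. By the Hahn--Banach theorem there are finite signed measures $\nu_I$ on
$\Sigma$, not all zero, such that $\sum_I\int F^\phi_I\,d\nu_I=0$ for all $\phi\in\cD$.
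Averaging over $W$ does not change the functional on $W$-maps. So we may assume that the
$\nu_I$ transform under $W$ like the coordinates of $U$. By Fubini's theorem, the bounded
function
$$g(x)=\sum_I\int_\Sigma\chi_I(u,x)\,d\nu_I(u)$$
vanishes almost everywhere.

For $t\in\R^k$ write $ut=\sum t_iu_i$. The Fourier transform of $\sgn$ is a non-zero
multiple of the principal value of $1/t$, and that of a constant is a Dirac measure. Hence
the Fourier transform of $\chi_I(u,\cdot)$ is the distribution
$$\psi\longmapsto c_{|I|}\;\mathrm{p.v.}\!\int_{\R^I}\psi(ut)\prod_{i\in I}\frac{dt_i}{t_i},
\qquad c_{|I|}\neq0.$$
Let $r$ be the largest size of a set $I$ with $\nu_I\neq0$. Let $Z\subset\R^d$ be the
closed cone of all $ut$ where $u\in\Sigma$ and $t$ has fewer than $r$ non-zero
coordinates. Testing $\widehat g=0$ against $\psi\in C_c^\infty(\R^d\setminus Z)$ gives
\begin{equation}\label{radon}
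\sum_{|I|=r}\int_\Sigma\int_{\R^I}\psi(ut)\prod_{i\in I}\frac{dt_i}{t_i}\;d\nu_I(u)=0,
\end{equation}
where the integrals converge absolutely.

Let $Y$ be the space of pairs $(u,t)\in\Sigma\times\R^k$ such that $t$ has exactly $r$
non-zero coordinates. The measures $d\nu_I\prod dt_i/t_i$ form a non-zero signed Radon
measure on $Y$. It is $W$-invariant, because a flip multiplies both factors by the same
sign. So its image on $Y/W$ is non-zero. Since $\Sigma$ is skew, $(u,t)\mapsto ut$ defines
an injective map $Y/W\to\R^d\setminus Z$. This map is proper, hence a closed embedding.
The image measure on $\R^d\setminus Z$ is therefore non-zero, which
contradicts~(\ref{radon}).
\end{proof}

Put $T_1=U_{\geq3}$ and $T_2=\cdots=T_j=U$. For $\phi\in\cD$, let
$F_l[\phi]\colon V\to T_l$ be the $T_l$-component of $F^\phi|_V$. Maps of this form are
called \emph{realized}.

\begin{lemma}\label{generic}
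Assume~(\ref{range}). Fix $i\in\{1,\ldots,j\}$ and Lipschitz $W$-maps
$\Phi_l\colon V\to T_l$ for $l\neq i$. Then, for a dense set of tuples
$(\phi_l)_{l\neq i}\in\cD^{j-1}$, the set of common zeros of the maps
$\Phi_l+F_l[\phi_l]$, $l\neq i$, is skew.
\end{lemma}

\begin{proof}
Call a pair of frames $(u,u')$ \emph{bad} if they lie in different orbits and their spans
meet non-trivially. Let $r$ be the number of lines common to $\{\R u_a\}$ and
$\{\R u'_a\}$, so that $0\leq r\leq k-1$. Since the zero set is $W$-invariant, we need only
exclude bad pairs with $u_a=u'_a$ for $a\leq r$. For $r\geq1$ these form a manifold $B_r$.
For $r=0$ they are parametrized by the manifold $B_0$ of quadruples $(u,u',t,t')$ with
$t,t'\in S^{k-1}$, with $ut=u't'$, and with no common line. We have
\begin{align*}
\dim B_0&=2\dim V-(d-2k+1),\\
\dim B_r&=2\dim V-rd+\tbinom{r+1}2\qquad(r\geq1).
\end{align*}

At each point of $B_r$, the functions
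\begin{equation}\label{indep}
\chi_I(u,\cdot)\ \ (I\neq\emptyset)\qquad\text{and}\qquad
\chi_I(u',\cdot)\ \ (I\not\subset[r])
\end{equation}
are linearly independent in $L^1(\gamma)$. Indeed, take a linear relation, and let $c_I$
be the coefficients of the second family. For $a>r$, the jump of the relation across
$(u'_a)^\perp$ at a general point is $2\sum_{I\ni a}c_I\chi_{I\setminus a}(u',\cdot)$. All
sign patterns of the other $k-1$ hyperplanes of $u'$ occur on $(u'_a)^\perp$, so $c_I=0$
whenever $a\in I$. The relation thus involves only the first family, which is independent.

Among the scalar equations saying that the maps $\Phi_l+F_l[\phi_l]$ vanish at $u$ and at
$u'$, keep those whose index appears in~(\ref{indep}). They have the form
$$\Phi(p)+\Lambda_p\phi=0,\qquad p\in B_r,\quad\phi\in\cD^{j-1},$$
where $\Lambda_p\colon\cD^{j-1}\to\R^{n_r}$ is linear and, by the independence just
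proved, surjective. Counting the equations gives
$$n_r\geq2(\dim V-\delta-N)-(j-1)(2^r-1)+\tbinom{r+1}2,$$
with equality if $i\neq1$.

We claim that $n_r>\dim B_r$. For $r=0$ this follows at once from~(\ref{range}). For
$r\geq1$ we need $f(r)>2(\delta+N)$, where $f(r)=rd-(2^r-1)(j-1)$. The function $f$ is
concave, and
$$f(k-1)-f(1)=(k-2)d-(2^{k-1}-2)(j-1)\geq0$$
because $d\geq Nj/k$ and $(k-2)N/k\geq2^{k-1}-2$. So $f(r)\geq f(1)=d-j+1$, and the claim
follows from~(\ref{range}).

Given $p_0\in B_r$, choose a subspace $\mathcal E\subset\cD^{j-1}$ that $\Lambda_{p_0}$
maps isomorphically onto $\R^{n_r}$. Then $\Lambda_p|_{\mathcal E}$ is invertible for all
$p$ in a compact coordinate ball $K$ around $p_0$. Fix $\phi\in\cD^{j-1}$. The
$\psi\in\mathcal E$ for which $\phi+\psi$ solves the equations somewhere in $K$ form the
image of the Lipschitz map
$$K\to\mathcal E,\qquad
p\mapsto-(\Lambda_p|_{\mathcal E})^{-1}\big(\Phi(p)+\Lambda_p\phi\big).$$
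This image has measure zero, as $\dim K<\dim\mathcal E$. Hence the tuples with no solution
in $K$ are dense, and they form an open set since $K$ is compact. Countably many such
balls cover all the $B_r$, and Baire's theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{realization}]
(iii)$\Rightarrow$(i). Start with a smooth nowhere zero $W$-map $(\Phi_1,\ldots,\Phi_j)$,
where $\Phi_l\colon V\to T_l$. We replace its components by realized maps one at a time,
keeping the whole map Lipschitz and nowhere zero.

Suppose that $\Phi_1,\ldots,\Phi_{i-1}$ are realized. By Lemma~\ref{generic}, after adding
small realized maps to the $\Phi_l$ with $l\neq i$, their common zero set $\Sigma$ is
skew. Since $V$ is compact, the whole map is still nowhere zero. This says precisely that
$\Phi_i$ has no zero on $\Sigma$. By Lemma~\ref{interpolation}, some realized map
$V\to T_i$ has no zero on $\Sigma$ either, and we put it in place of $\Phi_i$. After $j$
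steps we have $\phi_1,\ldots,\phi_j\in\cD$ such that
\begin{equation}\label{nozero}
\big(F^{\phi_1}_{\geq3},F^{\phi_2},\ldots,F^{\phi_j}\big)\quad\text{has no zero on }V.
\end{equation}

For small $\varepsilon>0$, the measures $(1+\varepsilon\phi_1)\gamma$ and
$(1+\varepsilon\phi_1+\varepsilon\phi_l)\gamma$, $2\leq l\leq j$, are positive multiples
of masses. Suppose that they have a common equipartition $h_\varepsilon$ for a sequence of
values $\varepsilon\to0$. Then
\begin{equation}\label{eps}
F^\gamma(h_\varepsilon)=-\varepsilon F^{\phi_1}(h_\varepsilon),\qquad
F^{\phi_l}(h_\varepsilon)=0\quad(l\geq2).
\end{equation}
We may assume that $h_\varepsilon$ converges in $(S^d)^k$. The limit is a zero of
$F^\gamma$, hence a point $u\in V$. By Lemma~\ref{gauss} and~(\ref{eps}), the
$\Omega$-coordinate of $h_\varepsilon$ is $O(\varepsilon)$, so
$F^\gamma_{\geq3}(h_\varepsilon)=O(\varepsilon^2)$. Using~(\ref{eps}) again,
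$F^{\phi_1}_{\geq3}(h_\varepsilon)=O(\varepsilon)$. Thus $u$ contradicts~(\ref{nozero}).

\smallskip
(i)$\Rightarrow$(ii). A section with compact zero set has an Euler class in twisted
cohomotopy with compact supports. This class is invariant under homotopies with compact
zero set. If $\mu_1,\ldots,\mu_j$ have no common equipartition, the class of the section
$(F^{\mu_1},\ldots,F^{\mu_j})$ of $U^{\oplus j}$ over $\cH/W$ is zero. Deform $\mu_1$
linearly into $\gamma$, and the other components linearly to zero. The zeros of the first
component form a closed subset of $[0,1]\times(S^d)^k$ contained in $[0,1]\times\cH$, so
this homotopy has compact zero set. Next deform $F^\gamma_{\geq3}$ to zero; the zero set
remains $V/W$.

We have reached the section $(F^\gamma_{\leq2},0)$ of $U_{\leq2}\oplus\zeta$. Its class is
the product of $e(\zeta)$ with the class of $F^\gamma_{\leq2}$. By Lemma~\ref{gauss},
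multiplication by the latter is a suspension isomorphism from $\Sph^\zeta(V/W)$ to the
compactly supported group of $(V\times\Omega)/W$. Hence $e(\zeta)=0$.

\smallskip
(ii)$\Rightarrow$(iii). By~(\ref{range}), $\dim V\geq d-1\geq2\delta+3$. So
Proposition~\ref{crabb} applies.
\end{proof}

\section{Cohomotopy input}\label{cohomotopy}
We now give an arithmetic criterion for the vanishing of $e(\zeta)$. Consider the integer
polynomials of degree $N$
$$z(y)=y_1y_2^2\cdots y_k^{2^{k-1}},\qquad
P(y)=\sum_{\sigma\in\Sym_k}z(y_{\sigma(1)},\ldots,y_{\sigma(k)}).$$
Let $\lambda_i$ be the $i$-th coordinate character of $G$ and $x_i=w_1(\lambda_i)$, so
that $H^*(BG;\F_2)=\F_2[x_1,\ldots,x_k]$. By the Moore determinant identity, $P(x)$ is the
product of all non-zero linear forms in the $x_i$. In other words, $P(x)$ is the
restriction of $w_N(U)$ to $BG$.

\begin{definition}\label{defmn}
Put $L=2k(\delta+1)$ and $m=2^L$. For $j\geq3m^3$, let $n$ be the largest multiple of
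$m^2$ with $m(n+m^2+1)\leq j-1$. Thus
\begin{equation}\label{mn}
j-3m^3\leq mn\leq j.
\end{equation}
A monomial $y_1^{a_1}\cdots y_k^{a_k}$ is \emph{small} if $ma_i<d$ for all $i$.
\end{definition}

\begin{theo}\label{vanishing}
Let $j\geq3m^3$, and let $s$ be an integer with $\delta<7\cdot2^{k-3}s$. If $2^s$ divides
the coefficient of every small monomial in $P^n$, then $e(\zeta)=0$ in $\Sph^\zeta(V/W)$.
\end{theo}

The proof is given at the end of the section. It takes place in the commutative ring
spectrum $R=\tau_{\leq\delta}\Sph_{(2)}$, the Postnikov truncation of the 2-local sphere.
The first lemma makes the change of variables of~\cite{CGG} available in $R$-theory.

\begin{lemma}\label{frobenius}
Let $\Gamma$ be $G$ or $W$.
\begin{enumerate}
\item[(a)] For every real representation $\xi$ of $\Gamma$, the bundle $m\xi$ over
$B\Gamma$ is $R$-orientable.
\item[(b)] If $i>0$ is even and $a,a'\in R^i(B\Gamma)$ have the same image in mod~2
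cohomology, then $a^{m^2}=(a')^{m^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The 2-part of $|W|=2^kk!$ divides $2^{2k}$. So $2^{2k}$ annihilates the positive degree
cohomology of $\Gamma$ with any 2-local coefficients.

(a) The obstruction to orientability is additive in the bundle and lies in the group
$[B\Gamma,BGL_1R]$, see~\cite{May}. This group is filtered by subquotients of
$H^1(\Gamma;\Z_{(2)}^\times)$, which has exponent at most 2, and of
$H^{t+1}(\Gamma;\pi_tR)$ for $1\leq t\leq\delta$. Hence it is annihilated by $m$.

(b) In the same way, $m$ annihilates $R^t(B\Gamma)$ for all $t>0$. The image of $b=a'-a$
in $H^i(\Gamma;\Z_{(2)})$ is divisible by 2, so the image of $b^{2k}$ is zero. Thus
$b^{2k}$ lifts to $\tau_{\geq1}R$. The multiplication
$(\tau_{\geq1}R)^{\wedge(\delta+1)}\to R$ is null, as its source is $\delta$-connected.
Therefore $b^L=0$. Since $m$ divides $\binom{m^2}t$ for $0<t<L$, the binomial theorem
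gives $(a+b)^{m^2}=a^{m^2}$.
\end{proof}

The second lemma lets us pass from $G$ to $W$. We write $\tr$ and $\res$ for the transfer
and the restriction associated with $G\leq W$.

\begin{lemma}\label{transfer}
For $t\geq0$, we have $w_N(U)^{2^t}=\tr\big(z(x)^{2^t}\big)$ in $H^*(BW;\F_2)$.
\end{lemma}

\begin{proof}
A Sylow 2-subgroup of $W$ is a product of iterated wreath products of $\Z/2$. By
Quillen's theorem on wreath products~\cite[\S3]{Qu}, $H^*(BW;\F_2)$ is therefore detected
on the elementary abelian 2-subgroups $A\leq W$. On $G$, and hence on its subgroups, both
sides restrict to $P(x)^{2^t}$.

Suppose that $A\not\leq G$. By the double coset formula, the right side restricts to a sum
of transfers from the proper subgroup $A\cap G$ of $A$. Such transfers vanish because $A$
is elementary abelian. For the left side, by~(\ref{fixed}) it suffices to show that $A$ is
not transitive on the vertices of the cube. If it were, it would act freely on them, being
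abelian, and it would have order $2^k$. Diagonalizing its action on $\R^k$ would then show
that $A$ is generated by reflections. But every reflection in $W$ other than a flip fixes
a vertex. So $A$ would lie in $G$.
\end{proof}

The third lemma is the source of the number $7\cdot2^{k-3}$. Equivariant Hopf maps and
their smash powers are used in a similar way in the study of root invariants;
compare~\cite{BG}.

\begin{lemma}\label{octonions}
If $\delta<7\cdot2^{k-3}s$, then $2^se(U)=0$ in $R^U(BG)$.
\end{lemma}

\begin{proof}
The standard basis of the octonions $\Oc$ gives them a grading by $\F_2^3$. So
$\{\pm1\}^3$ acts on $\Oc$ by automorphisms, with fixed subalgebra $\R$. The Hopf map
$(a,b)\mapsto(|a|^2-|b|^2,\,2a\bar b)$ is a based equivariant map
$S^{\operatorname{Im}\Oc\oplus\Oc}\to S^{\Oc}$. On fixed points it is the real Hopf map
$S^1\to S^1$, of degree $\pm2$. Take the smash product of $2^{k-3}$ copies, permuted
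freely and transitively by $\{\pm1\}^{k-3}$. This gives a stable $G$-map
$$\theta\colon S^Q\to S^0,\qquad Q^G=0,\quad\dim Q=7\cdot2^{k-3},$$
of degree $\pm2$ on $G$-fixed points.

For a representation $\xi$, let $a_\xi\colon S^0\to S^\xi$ be the inclusion. The ring of
stable $G$-maps $S^0\to S^0$ is the Burnside ring, and the coefficient of $[G/G]$ is the
degree on $G$-fixed points~\cite[Chapter~II]{tD}. Hence
$\theta a_Q=\pm2+\sum_{H\neq G}c_H[G/H]$. For $H\neq G$, the map $a_U$ is
$H$-equivariantly null by~(\ref{fixed}), so $[G/H]\,a_U=0$. It follows that
$$2^sa_U=\pm\,\theta^sa_Q^s\,a_U.$$
In the twisted $R$-cohomology of $BG$, the class $a_U$ becomes $e(U)$, and $\theta^s$
becomes an element of $[BG^{sQ},R]$. This group is zero, since all cells of the Thom
spectrum $BG^{sQ}$ have dimension at least $s\dim Q>\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{vanishing}]
By~(\ref{fixed}), $U$ has a non-zero $\Sym_k$-fixed vector. So $e(\zeta)$ pulls back to
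zero along the covering $V/\Sym_k\to V/W$, which has degree $2^k$. By the transfer,
$e(\zeta)$ vanishes after inverting~2. It remains to work 2-locally. The spectrum
$(V/W)^{-\zeta}$ has dimension $\delta$, so $\Sph^\zeta(V/W)_{(2)}$ injects into
$R^\zeta(V/W)$. Thus it suffices to show that the Euler class vanishes in $R$-theory.

Choose orientations as in Lemma~\ref{frobenius}(a), and put
$$E=e(mU)\in R^{mN}(BW),\qquad y_i=e(m\lambda_i)\in R^m(BG).$$
Their mod~2 reductions are $w_N(U)^m$ and $x_i^m$. Since $P(x)^m=P(x_1^m,\ldots,x_k^m)$
mod~2, the classes $\res E$ and $P(y)$ have the same reduction. By Lemma~\ref{transfer},
so do $E$ and $\tr z(y)$. As $m^2$ divides $n$, Lemma~\ref{frobenius}(b) gives
$$\res E^n=P(y)^n,\qquad E^{m^2}=\big(\tr z(y)\big)^{m^2}.$$
The projection formula now yields
\begin{equation}\label{key}
E^{\,n+m^2+1}=\big(\tr z(y)\big)^{m^2-1}\cdot\tr\big(z(y)\cdot\res E\cdot P(y)^n\big).
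\end{equation}

Pull this identity back to the covering $V/G\to V/W$. Over $V/G$, the $i$-th vector of the
frame is a nowhere zero section of $d\lambda_i$. So every monomial in the $y_i$ that is
not small vanishes there, and $P(y)^n$ becomes divisible by $2^s$. By
Lemma~\ref{octonions}, $2^s\res E=0$. Hence~(\ref{key}) vanishes over $V/W$. Finally,
$\zeta$ contains $m(n+m^2+1)$ copies of $U$, so its Euler class is a multiple
of~(\ref{key}).
\end{proof}

\section{Binary expansions}\label{binary}
It remains to verify the hypothesis of Theorem~\ref{vanishing}. We first use only the
leading binary digit of the exponent. Put $\kappa=2^{k-2}+\frac12$, and note that
\begin{equation}\label{kappa}
\kappa\geq\frac{15}{14}\cdot\frac Nk.
\end{equation}
This is an equality for $k=3$, is checked directly for $k=4$, and follows from
$N/k<2^k/5$ for $k\geq5$. The next lemma uses the same factorization as the proof of the
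upper bound in~(\ref{bounds}).

\begin{lemma}\label{leading}
Let $2^t\leq q<2^{t+1}$. Every monomial with odd coefficient in $P^q$ has an exponent at
least
$$q+(2^{k-1}-1)2^t\;\geq\;\kappa(q+1)-1.$$
\end{lemma}

\begin{proof}
Modulo 2 we have $P^q=P(y_1^{2^t},\ldots,y_k^{2^t})\,P^{q-2^t}$. Each monomial of the
first factor has an exponent equal to $2^{t+k-1}$. In the second factor all exponents are
at least $q-2^t$. The displayed inequality follows from $2^t\geq(q+1)/2$.
\end{proof}

\begin{theo}\label{alllarge}
If $0\leq\delta<7\cdot2^{k-3}$ and $j\geq2^{6k(\delta+1)+6}$, then $\Delta(j,k)>d$. In
particular,~(\ref{main1}) and~(\ref{main2}) hold for every $k\geq3$.
\end{theo}

\begin{proof}
The hypothesis on $j$ says that $j\geq64m^3$, so $mn\geq61j/64$ by~(\ref{mn}). By
Lemma~\ref{leading} and~(\ref{kappa}), a monomial with odd coefficient in $P^n$ has an
exponent $a_i$ with
$$ma_i\geq\kappa mn\geq\frac{15}{14}\cdot\frac{61}{64}\cdot\frac Nk\,j
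\geq\frac Nk(j+1)>d.$$
The last two inequalities use $j\geq48$ and $\delta<N$. Thus all small monomials have even
coefficients, and Theorem~\ref{vanishing} with $s=1$ gives $e(\zeta)=0$. Since $j\geq8k$,
Remark~\ref{rangerem} gives $d-j\geq4N>2(\delta+N)$. So~(\ref{range}) holds, and
$\Delta(j,k)>d$ by Theorem~\ref{realization}.

For $d=\lceil Nj/k\rceil$ we have $\delta\leq k-1<7\cdot2^{k-3}$, which
gives~(\ref{main1}). If~(\ref{main2}) failed for a large $j$, we could take
$d=\Delta(j,k)$ and obtain a contradiction.
\end{proof}

Higher powers of 2 come from the remaining digits. Below, $\{x\}$ denotes the fractional
part of $x$.

\begin{lemma}\label{carries}
Suppose that $\{a_1/2^t\}>N\{q/2^t\}$ for at least $s$ positive integers $t$. Then $2^s$
divides the coefficient of $y_1^{a_1}\cdots y_k^{a_k}$ in $P^q$.
\end{lemma}

\begin{proof}
Let $v$ run over the exponent vectors of $P$. The coefficient is a sum of multinomial
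coefficients $q!/\prod_vq_v!$ with $\sum q_v=q$ and $\sum q_vv_1=a_1$. By Legendre's
formula, such a term has 2-adic valuation
$$\sum_{t\geq1}\Big(\sum_v\{q_v/2^t\}-\{q/2^t\}\Big),$$
a sum of non-negative integers. If the $t$-th summand is zero, then
$\{a_1/2^t\}\leq\sum_vv_1\{q_v/2^t\}\leq N\{q/2^t\}$.
\end{proof}

\begin{definition}
Fix a binary word $\omega$, of length $\ell$, such that the closed interval from
$0.\omega$ to $0.\omega+2^{-\ell}$ lies in the open interval
$\big(\frac1k,\frac1k+\frac1{Nk^2}\big)$. For $k=3$ one can take $\omega=0101011$. Let
$\beta(j)$ be the number of occurrences of $\omega$ in the binary expansion of
$\lfloor j/k\rfloor$.
\end{definition}

\begin{theo}\label{logarithmic}
For each $k\geq3$ there is a constant $C_k$ such that, for all $j$,
$$\Delta(j,k)\geq\frac{2^k-1}{k}\,j+\frac{\beta(j)}{7k^2}-C_k.$$
In particular,~(\ref{main3}) holds.
\end{theo}

\begin{proof}
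Call $t$ a \emph{position} if $\omega$ occupies the digits of weights
$2^{t-1},\ldots,2^{t-\ell}$ of $\lfloor j/k\rfloor$. Then
$\{j/(k2^t)\}=\frac1k+\eta$, where $\eta$ lies in a fixed compact subinterval of
$(0,1/(Nk^2))$. Note that $k$ does not divide $N$. Otherwise the order of 2 modulo the
least prime factor $p$ of $k$ would divide both $k$ and $p-1$, and so would be~1. Hence
$\frac1k\leq\{N/k\}\leq1-\frac1k$, and at every position the numbers
$$\Big\{\frac j{2^t}\Big\}=k\eta\qquad\text{and}\qquad
\Big\{\frac{Nj}{k2^t}\Big\}=\Big\{\frac Nk\Big\}+N\eta$$
lie in fixed compact subsets of $(0,\frac1{Nk})$ and $(\frac1k,1)$, respectively. Choose
an integer $C\geq3$ such that $4N2^{-C}$ is less than the distance from each of these
compact sets to the ends of its interval.

We claim that $\Delta(j,k)>d$ whenever $j$ is large and
\begin{equation}\label{budget}
7k(\delta+1)+C\leq\beta(j).
\end{equation}
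Since $3L=6k(\delta+1)$, there are at least $\delta+1$ positions $t\geq3L+C$. In
particular $j\geq4m^3$. Let $y_1^{a_1}\cdots y_k^{a_k}$ be a small monomial of degree
$Nn$. By~(\ref{mn}),
$$d>ma_1>N(j-3m^3)-(k-1)d=d-\delta-3Nm^3,$$
so $|ma_1-Nj/k|\leq4Nm^3$. Also $|mn-j|\leq3m^3$. At a position $t\geq3L+C$ we have
$2^t\geq2^Cm^3$, and the choice of $C$ gives
$$\Big\{\frac{a_1}{2^{t-L}}\Big\}>\frac1k>N\Big\{\frac n{2^{t-L}}\Big\}.$$
By Lemma~\ref{carries}, Theorem~\ref{vanishing} applies with $s=\delta+1$.
Condition~(\ref{range}) holds for large $j$, because~(\ref{budget}) implies
$\delta\leq\log_2j$. The claim follows from Theorem~\ref{realization}.

Now let $d$ be the largest integer such that $kd-Nj$, in place of $\delta$,
satisfies~(\ref{budget}). Then $\Delta(j,k)\geq d+1$, by the claim if $kd\geq Nj$ and
by~(\ref{bounds}) otherwise. By maximality,
$$d+1>\frac Nk\,j+\frac{\beta(j)-C}{7k^2}-\frac1k.$$
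This proves the inequality for large $j$, and the remaining $j$ are absorbed in $C_k$.

Finally, cut the binary expansion of $\lfloor j/k\rfloor$ into disjoint blocks of length
$\ell$. By the weak law of large numbers, $\beta(j)\geq2^{-\ell-1}\ell^{-1}\log_2j$ for
all $j$ outside a set of density zero. This gives~(\ref{main3}).
\end{proof}

\section{Counterexamples via mod 2 cohomology: an example}\label{example}
The large threshold in~(\ref{main1}) is the cost of Lemma~\ref{frobenius}. When the gap is
zero, that lemma is not needed.

\begin{proposition}\label{small}
If $k\geq3$ and $j\geq4k$, then $\Delta(j,k)>(2^k-1)j/k$. Thus Ramos's conjecture fails
for every $j\geq4k$ such that $k$ divides $(2^k-1)j$.
\end{proposition}

\begin{proof}
By~(\ref{bounds}) we may assume that $d=Nj/k$ is an integer, so that $\delta=0$.
Remark~\ref{rangerem} gives $d-j\geq2N$, which is~(\ref{range}). By
Theorem~\ref{realization}, it suffices to find a nowhere zero section of $\zeta$.

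A flip acts on $U$ with determinant $(-1)^{2^{k-1}}=1$, and a transposition with
determinant $(-1)^{2^{k-2}}=1$. Their degrees on $(S^d)^k$ are $(-1)^{d+1}$ and $(-1)^d$,
so one of them reverses the orientation of $\cH\cong V\times\Omega$. Cancelling the common
summand $U_{\leq2}$, we get $w_1(\zeta)\neq w_1(V/W)$. Since $\rank\zeta=\dim V$, the only
obstruction to a nowhere zero section is the twisted integral Euler class. By Poincar\'e
duality it lies in a group of order two, and it is detected by the top Stiefel--Whitney
class of $\zeta$.

By Lemma~\ref{transfer}, the latter is a multiple of
$w_N(U)^{j-1}=\tr\big(z(x)P(x)^{j-2}\big)$. Over $V/G$ we have $x_i^d=0$. By
Lemma~\ref{leading}, every monomial of $z(x)P(x)^{j-2}$ has an exponent at least
$\kappa(j-1)$. By~(\ref{kappa}) this is at least $d$ when $j\geq15$. The only remaining
case is $(j,k,d)=(12,3,28)$, where Lemma~\ref{leading} gives an exponent at least
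$10+3\cdot8>28$. So the obstruction vanishes.
\end{proof}

For instance,
$$\Delta(12,3)\geq29,\qquad\Delta(16,4)\geq61,\qquad\Delta(20,5)\geq125,$$
whereas the conjectured values are 28, 60 and 124. The masses in the proof of
Theorem~\ref{realization} have continuous positive densities, and can be taken arbitrarily
close to the standard Gaussian.

\medskip
Our method needs several masses, since it replaces one while the others cut out a set of
small dimension. It therefore says nothing about $\Delta(1,k)$. For $j\geq5k$,condition~(\ref{range}) holds at $d=\lceil Nj/k\rceil$, because $5(N-k)\geq2(N+k-1)$. So
Theorem~\ref{realization} turns the following question into one of stable homotopy theory,
and~(\ref{main1}) leaves only finitely many cases of it for each $k$.

\begin{question}
Does Ramos's conjecture fail for every $k\geq3$ and every $j\geq5k$?
\end{question}

\end{document}
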